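# Thin groups with property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $n$ we construct a Zariski-dense subgroup of infinite index in $\mathrm{SL}_n(\mathbb Z)$ that has Kazhdan's property (T). It is finitely presented, is quasi-isometrically embedded in $\mathrm{SL}_n(\mathbb R)$, preserves a properly convex cone, and deforms nontrivially through discrete faithful representations.

## 1. Introduction

Which rigidity properties single out lattices among discrete Zariski-dense subgroups?

In a *product* of simple Lie groups, fiber products give rigid subgroups that are not lattices. Bass–Lubotzky [BL] and Lubotzky [Lu] found superrigid ones. Tsouvalas [Ts] found ones all of whose discrete faithful representations are quasi-isometric embeddings. Mj–Mondal [MM] studied when fiber products have property (T). These constructions need the product structure.

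In a *simple* Lie group, Danciger–Guéritaud–Kassel [DGK] constructed discrete Zariski-dense subgroups of infinite covolume that contain higher-rank lattices. These groups split, so they lack (T). Rings such as $\mathbb Z[x]$ give Zariski-dense Kazhdan subgroups of $\mathrm{SL}_n(\mathbb R)$ that are not lattices [EJ], but these are not discrete.

To my knowledge, every previously known discrete Zariski-dense Kazhdan subgroup of a real simple Lie group is a lattice. In fact, failure of (T) is a standard way to show that a Zariski-dense subgroup of $\mathrm{SL}_n(\mathbb Z)$ is *thin*, meaning of infinite index; see [Le] for a recent instance.

**Theorem.** *For every sufficiently large $n$ there is a subgroup $\Gamma<\mathrm{SL}_n(\mathbb Z)$ such that:*

1. *$\Gamma$ has property (T) and is finitely presented;*
2. *$\Gamma$ is Zariski dense in $\mathrm{SL}_n(\mathbb R)$ and has infinite index in $\mathrm{SL}_n(\mathbb Z)$;*
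3. *$\Gamma$ preserves a nonempty open convex cone in $\mathbb R^n$ whose closure contains no line;*
4. *the inclusion $\Gamma\to\mathrm{SL}_n(\mathbb R)$ is a quasi-isometric embedding;*
5. *the inclusion is not locally rigid: it deforms nontrivially through faithful quasi-isometric embeddings.*

So for discrete Zariski-dense subgroups of simple Lie groups, property (T) implies neither finite covolume nor local rigidity. We do not estimate the least admissible $n$. The groups have unbounded representations with infinite kernel, so they do not answer [Ts, Question 1.3].

**The idea.** We take two arithmetic subgroups of split orthogonal groups in dimension about $d$. In their free product we make $O(d^{3/2})$ pairs of reflections commute. For unitary representations these relations are strong enough to force (T). In small tensor representations, however, a reflection is the identity on most of the space, so the relations leave many free parameters. A positivity argument shows that an open set of parameters gives an invariant cone.

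The criterion in §2 is an angle argument in the tradition of [DJ, EJ]. The form $T_0$ in §4 is the one attached to orthogonal product vectors in [B+]. The representations in §6 are modelled on those of Tits and Vinberg [Vi].

**Notation.** In a unitary representation, $P_G$ is the projection onto the $G$-fixed vectors. The symbol $\mathbb E$ denotes the average over a finite index set, and $[q]=\{1,\dots,q\}$.

## 2. A criterion for property (T)

**Lemma 2.1.** *Let $G$ be generated by Kazhdan subgroups $A_1,A_2$. Let $C_i^1<A_1$ and $C_i^2<A_2$ be finite families of subgroups such that $C_i^1$ commutes with $C_i^2$ for each $i$. Suppose there is $\theta<1/2$ such that*
$$\mathbb E_iP_{C_i^j}\le P_{A_j}+\theta$$
*in every unitary representation of $A_j$, for $j=1,2$. Then $G$ has (T).*

*Proof.* Take a unitary representation of $G$ without invariant vectors, and write $P_j=P_{A_j}$. Let $v_j$ be $A_j$-fixed and put $u=v_1-v_2$. The projections $P_{C_i^1}$ and $P_{C_i^2}$ commute, so $(1-P_{C_i^1})(1-P_{C_i^2})u=0$. Hence $|u|^2\le|P_{C_i^1}u|^2+|P_{C_i^2}u|^2$. Averaging gives
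$$(1-2\theta)|u|^2\le |P_1u|^2+|P_2u|^2 .$$

Let $\lambda^2$ lie in the spectrum of $P_1P_2P_1$, with $0<\lambda<1$. Take for $v_1$ a unit approximate eigenvector, and put $v_2=P_2v_1/\lambda$. Up to arbitrarily small errors, $|u|^2=2(1-\lambda)$ and $|P_ju|=1-\lambda$. The inequality gives $\lambda\le2\theta$.

If $1$ were in the spectrum, it would therefore be isolated. It would then be an eigenvalue and give an invariant vector. Thus $\|P_1P_2\|\le2\theta<1$. Almost invariant unit vectors would be close to the images of both $P_1$ and $P_2$, so there are none. ∎

## 3. Reflection groups of even lattices

Let $H$ be the hyperbolic plane over $\mathbb Z$, with isotropic basis $e,f$ and $(e,f)=1$. Let $L=H^{d/2}$. A *root* is a vector $u\in L$ with $(u,u)=2$, and its reflection is $r_u(x)=x-(x,u)u$.

A sublattice $M\subset L$ is *admissible* if it is an orthogonal sum $H^a\oplus Z$ with $a\ge4$ and $Z$ totally isotropic, possibly zero. Let $A(M)<\mathrm O(L)$ be the group generated by the reflections in the roots of $M$.

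A product of such reflections differs from the identity by a tensor in $M\otimes M$ that is computed from the form on $M$ alone. So an isometry between admissible lattices induces an isomorphism of their groups, matching reflections.

For $e$ isotropic and $v\perp e$, the Eichler transformation is
$$E(e,v)x=x+(x,e)v-(x,v)e-\tfrac12(v,v)(x,e)e .$$
It is additive in $v$ and satisfies $gE(e,v)g^{-1}=E(ge,gv)$. If $v$ is a root, then $r_{v+e}r_v=E(e,-v)$.

Write an admissible lattice as an orthogonal sum $M=H^2\oplus M'$. Let $e_{\pm1},e_{\pm2}$ be the standard basis of $H^2$, with $(e_a,e_{-a})=1$. Put
$$X_a=E(e_a,M'),\qquad E=\langle X_{\pm1},X_{\pm2}\rangle,\qquad r_0=r_{e_1+e_{-1}} .$$

**Lemma 3.1.** *The group $A(M)$ equals $E\sqcup r_0E$ and has property (T). There is an absolute constant $C_0$ such that, in every unitary representation,*
$$|\xi-P_E\xi|^2\le C_0\max_a|\xi-P_{X_a}\xi|^2 .\tag{3.1}$$

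*Proof.* For $b\ne\pm a$ put $X_{ab}=E(e_a,\mathbb Ze_b)$. For $v,w\in M'$ we have
$$E(e_a,v)E(e_b,w)E(e_a,v)^{-1}=E(e_b,w-(v,w)e_a),$$
$$E(e_a,e_b)E(e_{-b},v)E(e_a,e_b)^{-1}\in E(e_{-b},v)E(e_a,-v)X_{a,-b}.$$
Index the $X_a$ by the short roots of $B_2$ and the $X_{ab}$ by the long roots. All other pairs of non-opposite root subgroups commute. So these subgroups form a $B_2$-grading of $E$ in the sense of [EJK].

The form on $M'$ takes the value $1$. The two formulas therefore show that, in each positive system, the subgroup of each non-simple root lies in the group generated by the other three. This means that the grading is *strong*.

By [EJK, Theorem 1.2], the union of the root subgroups of a strong $B_2$-grading is a Kazhdan subset. Applying this to the direct sum of all our groups $E$ gives a Kazhdan constant independent of $M$. Each element of $X_{ab}$ is a commutator of elements of $X_a$ and $X_b$, so (3.1) follows.

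Let $v\in M'$ be isotropic. The map $e\mapsto E(e,v)$ on $\mathbb Ze_a+\mathbb Ze_b$ is additive, and it is equivariant for $\langle X_{a,-b},X_{b,-a}\rangle\cong\mathrm{SL}_2(\mathbb Z)$. The pair $(\mathrm{SL}_2(\mathbb Z)\ltimes\mathbb Z^2,\mathbb Z^2)$ has relative property (T) [BHV, §4.2], and $M'$ has a basis of isotropic vectors. Hence almost invariant vectors for $E$ are uniformly almost invariant under every $X_a$. By (3.1), $E$ has (T).

The lattice $M'$ has a basis of roots, which is written down in the proof of Lemma 3.4. So $E\subset A(M)$. The reflection $r_0$ normalizes $E$ and has determinant $-1$. It remains to show that every root $u\in M$ lies in the $E$-orbit of $e_1+e_{-1}$.

The groups $X_{ab}$ act on $H^2\cong(\mathrm{Mat}_2(\mathbb Z),2\det)$ by elementary row and column operations. So we may assume that $u\perp e_{\pm1}$. Since $u$ is primitive modulo the radical of $M$, there is $w\in M$ orthogonal to $e_{\pm1}$ with $(u,w)=1$. Then $E(e_{-1},-u)E(e_1,-w)u=e_1+e_{-1}$. ∎

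A finite family $(B_i)_{i\in I}$ of subgroups of a lattice is an *$\varepsilon$-code* if every nontrivial unitary character of the lattice is trivial on at most $\varepsilon|I|$ of them. Equivalently, every subfamily with more than $\varepsilon|I|$ members generates the lattice. It is therefore enough to test homomorphisms to the groups $\mathbb F_p$.

**Lemma 3.2.** *Let $M=H^2\oplus M'$ and $M_i=H^2\oplus M_i'$ be admissible, with the same summand $H^2$. If $(M_i')$ is an $\varepsilon$-code in $M'$, then*
$$\mathbb E_iP_{A(M_i)}\le P_{A(M)}+C_0\varepsilon$$
*in every unitary representation of $A(M)$.*

*Proof.* We may assume there are no invariant vectors. Let $\Delta$ be the left side. The spectral theorem for the abelian group $X_a$ gives
$$\Delta\le\mathbb E_iP_{E(e_a,M_i')}\le P_{X_a}+\varepsilon .$$
Hence $\|(1-P_{X_a})\Delta^{1/2}\|^2\le\varepsilon$. For a unit vector $\xi$, the vector $\eta=\Delta^{1/2}\xi$ is fixed by $r_0$, so $P_E\eta=0$. Now (3.1) gives $|\eta|^2\le C_0\varepsilon$. ∎

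**Lemma 3.3.** *Let $a\ge k\ge2$ and $2^{-k}\le\varepsilon$. There is a finite family $F$ in $\mathrm O(H^a)$ with the following property. If a sublattice $B$ contains $k$ of the standard vectors $e_i$ and $k$ of the standard vectors $f_i$, then $(gB)_{g\in F}$ is an $\varepsilon$-code in $H^a$.*

*Proof.* Let $\mathrm{SL}_a(\mathbb Z)$ act in the standard way on the span of the $e_i$, and dually on the span of the $f_i$. By Zariski density, there is a family $F_1$ of at least $a/\varepsilon$ elements such that, for each standard vector $x$, any $a$ of the vectors $gx$ $(g\in F_1)$ are independent. This stays true modulo every prime not dividing some integer $N$. Let $F_2$ be a set of representatives for $\mathrm{SL}_a(\mathbb Z/N)$, and let $F$ be the family of products $g_2g_1$ with $g_j\in F_j$.

Let $\chi:H^a\to\mathbb F_p$ be nonzero, say on the span of the $e_i$. If $p\nmid N$, then for each $g_2$ it kills $g_2g_1B$ for fewer than $a$ choices of $g_1$. If $p\mid N$, then $g_2g_1$ is uniformly distributed modulo $p$, and $\chi$ kills $g_2g_1B$ with probability at most $p^{-k}$. ∎

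**Lemma 3.4.** *Let $k\ge2$ and $b\ge3(2k+4)$. Let $M_0=H^2\oplus H^k\oplus\mathbb Z^b$, with radical $\mathbb Z^b$ and projection $\zeta:M_0\to\mathbb Z^b$. There is a finite set $\Sigma$ of roots whose reflections generate $A(M_0)$, such that $\zeta(s),\zeta(s')$ are part of a basis of $\mathbb Z^b$ for all distinct $s,s'\in\Sigma$.*

*Proof.* Let $e,f,e',f'$ be the standard basis of two planes in $H^k$. Take $e'+f'+e$, $e+f$, and $e+f+x$ for every standard basis vector $x\neq e,f$ of $H^k\oplus\mathbb Z^b$. These are roots, and they form a basis of $H^k\oplus\mathbb Z^b$.

Let $\Sigma_0$ consist of these roots $v$ together with all $v+e_a$. By Lemma 3.1 its reflections generate $A(M_0)$. Any two of its elements are part of a basis of $M_0$, and together they involve at most two coordinates of $\mathbb Z^b$.

Identify $H^2\oplus H^k$ with $\mathbb Z^{2k+4}$. Let $\Sigma$ be the image of $\Sigma_0$ under the isometry
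$$(p,z)\mapsto\big(p,\;z+(p,p,p,0)\big)$$
of $M_0$. If $z$ is supported on two given coordinates, then one of the three copies of $p$ is untouched. So $(p,z)$ can be recovered from $z+(p,p,p,0)$ by an integral linear map. The condition on $\zeta$ follows. ∎

## 4. The configuration of roots

Let $d=d_1$ be large and even, and let $d_2\in\{d+2,d+4\}$. Put
$$L_j=H^{d_j/2},\qquad W_j=L_j\otimes\mathbb R,\qquad A_j=A(L_j).$$
The group $A_j$ is infinite and normal in $\mathrm O(L_j)$, so it has finite index by the normal subgroup theorem [Ma]. In particular it is finitely presented, and its Zariski closure contains $\mathrm{SO}(W_j)$.

Write $R_{a,b}=\mathrm{Sym}^aW_1\otimes\mathrm{Sym}^bW_2$. We multiply these spaces inside the symmetric algebra of $W_1\oplus W_2$.

In a bipartite graph, call a set of vertices on one side *special* if its elements have a common neighbour. The empty set is special.

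**Proposition 4.1.** *For $d$ large there are finite sets of roots $U_j\subset L_j$ and a bipartite graph on $U_1\sqcup U_2$, with $O(d^{3/2})$ edges and no isolated vertices, with the following properties. Write $u\sim v$ for adjacency, and let $S=\mathrm{span}\{uv:u\sim v\}\subset R_{1,1}$.*

**(A)** *The roots in a special set are mutually orthogonal. The union of two special subsets of $U_j$ is part of a basis of $L_j$.*

**(B)** *The group*
$$\widetilde\Gamma=(A_1*A_2)\big/\big\langle\!\big\langle\,[r_u,r_v]:u\sim v\,\big\rangle\!\big\rangle$$
*has property (T).*

**(C)** *There is a linear form $T$ on $R_{2,2}$ such that $T(S\cdot R_{1,1})=0$ and $T(f^2)>0$ for all $f\in R_{1,1}\smallsetminus S$.*

**(D)** *For real matrices $C=(C_{uv})$ supported on the edges, the map $C\mapsto f_C=\sum C_{uv}\,u\otimes v$ is injective. Every $2\times2$ minor of $C$ is a linear combination of the $2\times2$ minors of $f_C$, with coefficients independent of $C$.*

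*Proof.* **Step 1: the graph.** Choose the following in order, independently of $d$:

- $\varepsilon\in(0,1)$ with $4C_0\varepsilon<1/4$;
- $k\ge2$ with $2^{-k}\le\varepsilon$, and $b\ge\max\{3(2k+4),\,2/\varepsilon\}$;
- $M_0$ and $\Sigma$ as in Lemma 3.4;
- $\delta\in(0,1)$ such that $\mathbb E_{s\in\Sigma}P_{\langle r_s\rangle}\le1-\delta$ in every unitary representation of $A(M_0)$ without invariant vectors, which exists by (T);
- $\ell$ with $(1-\delta)^{\ell/2}<1/4$.

A *position* is a pair $\pi=(\alpha,t)\in\Sigma^\ell\times[\ell]$. Let $\omega$ be the number of positions.

We make the next construction separately in $L=L_1$ and $L=L_2$. Write
$$L=H^2\oplus H^\nu\oplus(H^{2k+1}\otimes\mathbb Z^D),\qquad0\le\nu\le2k .$$
The third summand contains the totally isotropic sublattice
$$\Lambda=\langle e_1,\dots,e_k,f_{k+1},\dots,f_{2k}\rangle\otimes\mathbb Z^D,$$
of rank $r\asymp d$. The sublattice $\langle e_{2k+1},f_{2k+1}\rangle\otimes\mathbb Z^D\cong H^D$ is orthogonal to $\Lambda$. Inside it choose mutually orthogonal sublattices: a copy $H^2_\pi$ of $H^2$ for each position, and a copy $Q'$ of $H^{k\omega+2k-\nu}$. Put
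$$Q=H^2\oplus H^\nu\oplus Q'\cong H^{k\omega+2k+2}.$$
In $Q$ choose mutually orthogonal coordinate copies $B_\pi$ of $H^k$, one for each position.

Lemma 3.3 gives families $F$ in $\mathrm O(Q)$ and $F'$ in $\mathrm O(H^{2k+1})$, both independent of $d$. Let $F'$ act on $L$ through the third summand. Put $q=\lceil d^{3/4}\rceil$. A *unit* is a tuple
$$i=(h,g,x,y)\in F'\times F\times[q]\times[q].$$

For each unit $i$ and position $\pi$ we shall choose an injective homomorphism $z_{i\pi}:\mathbb Z^b\to\Lambda$. It gives an isometry
$$\psi_{i\pi}:M_0\longrightarrow h\big(H^2_\pi\oplus gB_\pi\oplus z_{i\pi}(\mathbb Z^b)\big).$$
The set $U_j$ consists of the roots $u^j(i,\pi,s)=\psi_{i\pi}(s)\in L_j$ with $s\in\Sigma$. We regard these as labelled vertices. Property (A) will show that distinct labels give distinct roots.

A *cell* is a triple $(i,\alpha,\beta)$ with $i$ a unit and $\alpha,\beta\in\Sigma^\ell$. Its two sides are
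$$\{u^1(i,(\alpha,t),\beta_t):t\in[\ell]\}\qquad\text{and}\qquad\{u^2(i,(\beta,t),\alpha_t):t\in[\ell]\}.$$
In each cell, join every vertex on the first side to every vertex on the second. This gives $O(d^{3/2})$ edges and no isolated vertices.

The neighbours of a vertex lie in one unit and in distinct positions. Hence special sets are orthogonal and have at most $\omega$ elements.

**Step 2: a limiting configuration.** For $i=(h,g,x,y)$, give $u^1(i,(\alpha,t),s)$ the *colour* $(h,g,x,\alpha)$, and give $u^2(i,(\beta,t),s)$ the colour $(h,g,y,\beta)$. Each side of a cell has a single colour, and a pair of colours is joined by at most one cell.

There are $O(d^{3/4})$ colours. So in each $W_j$ we can choose linearly independent rational subspaces $W_\chi$ of dimension $2b\ell$, one for each colour $\chi=(h,\dots)$, with $W_\chi\subset h\Lambda\otimes\mathbb R$.

A colour occurs in $q$ units, and in $\ell$ positions in each of them. Choose homomorphisms $z^0_{i\pi}:\mathbb Z^b\to\Lambda$ so that, for each of these units, the $\ell$ maps $hz^0_{i\pi}$ combine to an injection $\mathbb Z^{b\ell}\to W_\chi$. Choose them so that the spans of the $q$ images meet pairwise in $0$.

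For $u=u^j(i,\pi,s)$ put $u^0=hz^0_{i\pi}\zeta(s)$. By Lemma 3.4:

$(*)$ If two cells have the same colour on side $j$, then the vectors $u^0$, for $u$ in the union of their $j$-th sides, are linearly independent.

**Step 3: choice of the maps $z_{i\pi}$.** Fix a positive integer $\lambda$. Put $z_{i\pi}=\lambda Nz^0_{i\pi}+z'_{i\pi}$, where all entries of all the matrices $z'_{i\pi}$ are independent and uniform in $[N]$. We claim that if $d$ is large, then for every $\lambda$ and all large $N$ the following hold with positive probability.

(i) For each $(h,g,\pi)$, the $q^2$ subgroups $z_{i\pi}(\mathbb Z^b)$ form an $\varepsilon$-code in $\Lambda$.

(ii) The union of any two special sets is part of a basis of $L$.

Each condition says that certain integer matrices have full rank modulo every prime $p$. If this fails, it fails for $p=2$ or for a prime dividing a nonzero maximal minor. So we need only consider $p=O(N^r)$ in (i) and $p=O(N^{2\omega})$ in (ii).

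Put $\theta_p=\lceil N/p\rceil/N$. Modulo $p$, the entries satisfy a given system of $c$ independent affine equations with probability at most $\theta_p^c$.

In (i) there are $O(2^{q^2})$ subfamilies to consider, each supplying between $2q^2$ and $bq^2$ independent random vectors. If these do not span $\Lambda/p\Lambda$, then some $r-1$ of them span the rest. This has probability at most $(bq^2)^r\theta_p^{\,2q^2-r}$.

In (ii) there are $O(q^4)$ unions to consider. A union contains at most two roots with any given $(i,\pi)$. By Lemma 3.4, a given nontrivial linear relation modulo $p$ imposes $r$ independent affine equations. So the union is dependent modulo $p$ with probability at most $p^{2\omega}\theta_p^{\,r}$.

We have $\theta_p\le2/\min(p,N)$, and $\theta_p\to1/p$ as $N\to\infty$. For $d$ large, the total contribution of the primes $p>N$ tends to $0$. So the upper limit of the probability of failure is at most
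$$O\big(2^{q^2}(bq^2)^r\big)\sum_pp^{\,r-2q^2}+O(q^4)\sum_pp^{\,2\omega-r}.$$
This tends to $0$ as $d\to\infty$, because $q^2\asymp d^{3/2}$ and $r\asymp d$. The claim follows, and with it (A).

We have $u/(\lambda N)=u^0+O(1/\lambda)$, uniformly in $N$. By taking $\lambda$ large, we may assume that every $z_{i\pi}$ is injective and that the rescaled roots are as close as we wish to the vectors $u^0$.

**Step 4: proof of (B).** Consider a unitary representation of $A_1$ without invariant vectors. Let $p_{i\pi}$ be the projection onto the vectors fixed by $A(\psi_{i\pi}M_0)$.

Fix $h$ and $\pi$. As $(g,x,y)$ varies, the lattices $gB_\pi\oplus z_{i\pi}(\mathbb Z^b)$ form an $\varepsilon$-code in $Q\oplus\Lambda$. Indeed, a nontrivial character is nontrivial on $Q$, where Lemma 3.3 applies, or on $\Lambda$, where (i) applies. Lemma 3.2 gives
$$\mathbb E_{g,x,y}\,p_{i\pi}\le P_{A(h(H^2_\pi\oplus Q\oplus\Lambda))}+C_0\varepsilon\le P_{A(h(Q\oplus\Lambda))}+C_0\varepsilon .$$
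The lattice $h(Q\oplus\Lambda)$ contains $H^2\oplus H^\nu\oplus h\Lambda$, and the lattices $h\Lambda$ form an $\varepsilon$-code in $H^{2k+1}\otimes\mathbb Z^D$. A second application of Lemma 3.2, with $M=L_1$, gives
$$\mathbb E_i\,p_{i\pi}\le2C_0\varepsilon .\tag{4.1}$$

Let $C^j_{i\alpha\beta}$ be the group generated by the reflections in the $j$-th side of the cell $(i,\alpha,\beta)$. The groups attached to distinct positions of one unit commute. Writing $p_t=p_{i,(\alpha,t)}$, we get
$$\mathbb E_\beta P_{C^1_{i\alpha\beta}}=\prod_{t=1}^\ell\mathbb E_sP_{\langle r_{u^1(i,(\alpha,t),s)}\rangle}\le\prod_{t=1}^\ell\big(p_t+(1-\delta)(1-p_t)\big)\le(1-\delta)^{\ell/2}+\frac2\ell\sum_{t=1}^\ell p_t .$$
The last inequality holds on each joint eigenspace of the $p_t$.

By (4.1), the average over all cells is at most $1/4+4C_0\varepsilon<1/2$. The same bound holds for $A_2$. In $\widetilde\Gamma$ the groups $C^1_{i\alpha\beta}$ and $C^2_{i\alpha\beta}$ commute, so Lemma 2.1 gives (B).

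**Step 5: proof of (C) and (D).** These statements make sense for any vectors attached to the vertices, and they are unchanged by rescaling. We prove them for all configurations close to $(u^0)$.

By $(*)$ and the independence of the colour spaces, the products $u^0v^0$ over all edges are linearly independent. This persists nearby. So $C\mapsto f_C$ is injective and $S$ varies continuously.

Choose Euclidean structures on the $W_j$ that make the colour spaces orthogonal. For a cell $c$, let $p_c^j$ be the orthogonal projection onto the span of the vectors $u^0$ on its $j$-th side. Define
$$T_0(\xi\xi'\eta\eta')=\langle\xi,\xi'\rangle\langle\eta,\eta'\rangle-\sum_c\langle p^1_c\xi,\xi'\rangle\langle p^2_c\eta,\eta'\rangle .$$
The projections $p_c^1\otimes p_c^2$ are mutually orthogonal, and their sum is the projection onto $S$. So $T_0$ satisfies (C) for the configuration $(u^0)$.

To perturb $T_0$, it suffices to show that $\dim(S\cdot R_{1,1})$ is locally constant at $(u^0)$. Regard the edges as monomials in formal variables, one variable for each vertex. For any configuration there is a complex
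$$\bigoplus_{e\ne e'}R_{(2,2)-\deg\mathrm{lcm}(e,e')}\xrightarrow{\ \partial_2\ }\bigoplus_eR_{1,1}\xrightarrow{\ \partial_1\ }R_{2,2}.$$
Here $\partial_1$ multiplies by $e$ on the summand $e$. On the summand $(e,e')$, the map $\partial_2$ multiplies by
$$\frac{\mathrm{lcm}(e,e')}{e}[e]-\frac{\mathrm{lcm}(e,e')}{e'}[e'].$$

At $(u^0)$ this complex is graded by multidegree in the colours, where a complement to the colour spaces counts as one more colour. A single multidegree involves at most two colours on each side, and hence at most four cells. By $(*)$, the vectors of these cells are part of homogeneous bases of $W_1$ and $W_2$. In these bases the edges are actual monomials. Syzygies of monomials are generated by the pairwise ones [Ei, Lemma 15.1]. So the complex is exact in the middle at $(u^0)$.

Under a small perturbation neither rank can drop, and the sum of the two ranks cannot exceed the dimension of the middle term. So both ranks are locally constant, and the annihilator of $\mathrm{im}\,\partial_1=S\cdot R_{1,1}$ varies continuously. Any $T$ in this annihilator close to $T_0$ satisfies (C).

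For (D), the minors of $f_C$ always lie in the span of the minors of $C$, as quadratic functions of $C$. By semicontinuity of rank, it suffices to show that the two spans agree at $(u^0)$.

Take a minor of $C$ with rows $u,u'$ and columns $v,v'$. Consider the at most four cells joining their colours. If one of the four vertices lies in none of these cells, the minor is zero. Otherwise $(*)$ gives a linear form $u^*$ that equals $1$ on $u^0$, vanishes on the other vectors of these cells, and vanishes on the other colour spaces. Choose such forms for $u',v,v'$ as well. Then $(u^*\otimes v^*)(f_C)=C_{uv}$, and likewise for the other three entries. So the given minor is a linear combination of minors of $f_C$. ∎

## 5. Estimates for quadratic forms

Fix the data of Proposition 4.1, and fix Euclidean norms $|\cdot|$. We also write $|\cdot|$ for operator norms. From now on, the constants implicit in $\lesssim$ depend only on these data. Every statement also holds with the two sides exchanged.

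**Lemma 5.1.** *Let $\xi\in W_1$ and $\eta\in W_2$ be unit vectors, and put $\tau=T(\xi^2\eta^2)^{1/2}$. There are real numbers $x_u,y_v$ such that*
$$\Big|\xi-\sum x_uu\Big|\lesssim\tau,\qquad\Big|\eta-\sum y_vv\Big|\lesssim\tau,\qquad|x_uy_v|\lesssim\tau\quad\text{for }u\not\sim v .$$

*Proof.* If $\tau$ is not small, take $x=y=0$. Otherwise (C) gives a matrix $C$ supported on the edges with $|f_C-\xi\otimes\eta|\lesssim\tau$. By (D), $|C|\asymp1$ and all $2\times2$ minors of $C$ are $O(\tau)$. Hence $C=x\otimes y+O(\tau)$ with $|x|,|y|\asymp1$. This gives the third estimate, and also
$$\Big(\sum x_uu\Big)\otimes\Big(\sum y_vv\Big)=\xi\otimes\eta+O(\tau).$$
Rescaling $x$ and $y$ by reciprocal factors gives the first two estimates. ∎

By (A), a vector in the span of a special set has a well-defined *support*, independent of the special set chosen. The case $\tau=0$ of Lemma 5.1 gives the following.

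**(Z)** For nonzero $\xi$ and $\eta$, we have $T(\xi^2\eta^2)=0$ if and only if both lie in spans of special sets and every vertex of $\operatorname{supp}\xi$ is adjacent to every vertex of $\operatorname{supp}\eta$.

Identify $\mathrm{Sym}^2W_j$ with the space of quadratic forms on $W_j$, by $\xi^2\mapsto(\xi,\cdot)^2$. We write $m(\eta)$ for the quadratic form and $m(\eta,\eta')$ for its bilinear form. For a linear map $h$ put $h_*(\xi^2)=(h\xi)^2$. Define
$$\Phi:\mathrm{Sym}^2W_1\to\mathrm{Sym}^2W_2,\qquad(\Phi w)(\eta)=T(w\eta^2),$$
and define $\Phi$ in the other direction in the same way. Both $h_*$ and $\Phi$ preserve positive semidefiniteness.

For a special set $Y$ and $\kappa\ge1$, put
$$\mathcal E_Y=\{m:m(u,\cdot)=0\text{ for all }u\in Y\},\qquad\Pi_Y(\eta)=\mathrm{dist}(\eta,\mathrm{span}\,Y)^2,$$
$$\mathcal K_Y(\kappa)=\{m:\ t\,\Pi_Y\le m\le\kappa t\,\Pi_Y\text{ for some }t\ge0\}\subset\mathcal E_Y .$$

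**Lemma 5.2.** *There is $\kappa_0$ such that, for every $w\ge0$, the form $\Phi w$ is a finite sum of elements of the cones $\mathcal K_Y(\kappa_0)$ with $Y$ special.*

*Proof.* We may assume $w=\xi^2$ with $|\xi|=1$. Put $m=\Phi w$, and $\delta_v=m(v)$ for $v\in U_2$. We first establish three facts.

(a) *We have $|m(v,\cdot)|\lesssim\delta_v$.* Write $\xi=\xi_0+\xi_1$, where $\xi_0$ is the orthogonal projection of $\xi$ onto $\{\xi':\xi'v\in S\}$. By (C), $|\xi_1|^2\lesssim\delta_v$ and $m(v,\eta)=T(\xi_1^2v\eta)$.

(b) *For $0<t\le1$ we have $m(\eta)\gtrsim t\,\mathrm{dist}(\eta,\mathrm{span}\{v:\delta_v<t\})^2$.* Take $|\eta|=1$ and apply Lemma 5.1. The element $y_v\xi v$ is within $O(\tau)$ of $S$, so $y_v^2\delta_v\lesssim\tau^2=m(\eta)$. Thus $|y_v|\lesssim\tau/\sqrt t$ whenever $\delta_v\ge t$, and (b) follows.

(c) *There is $t_0\in(0,1]$, independent of $\xi$, such that $\{v:\delta_v<t_0\}$ is special.* Otherwise compactness gives a unit vector $\xi$ with $T(\xi^2v^2)=0$ for all $v$ in some non-special set. By (Z), any vertex of $\operatorname{supp}\xi$ is then a common neighbour of that set, a contradiction.

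List the set in (c) as $v_1,\dots,v_s$, so that the values $\delta_i=\delta_{v_i}$ are nondecreasing. Put $\delta_{s+1}=t_0$ and $Y_i=\{v_1,\dots,v_i\}$. By (b), $m\gtrsim\delta_{i+1}\Pi_{Y_i}$. So for a small constant $c>0$,
$$m'=m-c\sum_{i=0}^s\delta_{i+1}\Pi_{Y_i}\ \ge\ m/2 .$$
By (a), we still have $|m'(v_i,\cdot)|\lesssim\delta_i$.

Now complete squares successively in $v_1,\dots,v_s$. That is, put
$$m^{(i)}(\eta)=\min\{m'(\eta+\eta'):\eta'\in\mathrm{span}\,Y_i\}.$$
Then $m^{(i-1)}=m^{(i)}+l_i^2$, where $l_i=m^{(i-1)}(v_i,\cdot)/m^{(i-1)}(v_i)^{1/2}$. We take $l_i=0$ if $\delta_i=0$. We have
$$m^{(i-1)}(v_i)\gtrsim\delta_i,\qquad|m^{(i-1)}(v_i,\cdot)|\lesssim\delta_i+\sum_{a<i}|l_a|^2 .$$
By induction $|l_i|^2\lesssim\delta_i$. Also $l_i$ vanishes on $Y_{i-1}$, and $0\le m^{(s)}\lesssim\Pi_{Y_s}$. Therefore
$$m=\sum_{i=1}^s\big(l_i^2+c\delta_i\Pi_{Y_{i-1}}\big)+\big(m^{(s)}+ct_0\Pi_{Y_s}\big)$$
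is a decomposition of the required kind. ∎

For a special set $X$, write $r_X=\prod_{u\in X}r_u$. Below, $\perp$ always refers to the form $(\cdot,\cdot)$.

**Lemma 5.3.** *Let $X,Y\subset U_1$ be special, and let $g\in A_1$ satisfy $(g-1)Y^\perp\subset\mathrm{span}\,X$. Then $g=r_{X'}r_{Y'}$ for some $X'\subset X\smallsetminus Y$ and $Y'\subset Y$.*

*Proof.* For $f\in Y^\perp\cap L_1$ write $gf=f+\sum_{u\in X}c_uu$. By (A) the $c_u$ are integers. Comparing norms gives
$$\sum_{u\in X}c_u\big(c_u+(f,u)\big)=0 .$$
So $g$ fixes $(X\cup Y)^\perp$ pointwise.

For $u\in X\smallsetminus Y$, property (A) and unimodularity give $f\in L_1$ with $(f,u)=1$ that is orthogonal to the rest of $X\cup Y$. The equation shows that $gf\in\{f,f-u\}$. Hence $g$ agrees on $Y^\perp$ with $r_{X'}$ for some $X'\subset X\smallsetminus Y$.

The isometry $r_{X'}g$ fixes $Y^\perp$ pointwise, so $(r_{X'}g-1)W_1\subset\mathrm{span}\,Y$. The same argument, applied to the pair $(Y,\varnothing)$, gives $r_{X'}g=r_{Y'}$. ∎

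For $1\ne g\in A_j$, define a special set $N(g)$ on the other side as follows. If $g=r_X$ with $X$ special, then $N(g)$ is the set of common neighbours of $X$. Otherwise $N(g)=\varnothing$.

For a special set $Y\subset U_j$, call $g$ *$Y$-reduced* if $g\ne1$ and $g$ cannot be written as $r_Xr_Z$ with $X$ special, $X\cap Y=\varnothing$ and $\varnothing\ne Z\subset Y$.

**Lemma 5.4.** *There are constants $0<c_1\le C_1$ such that every $Y$-reduced element $g$ satisfies*
$$c_1|g|^2\,\Pi_{N(g)}\le\Phi\big((g-1)_*\Pi_Y\big)\le C_1|g|^2\,\Pi_{N(g)} .$$

*Proof.* As a tensor, $\Pi_Y$ is the sum of the squares of a basis of $Y^\perp$. So the kernel of the middle form consists of those $\eta$ with $T(\xi^2\eta^2)=0$ for all $\xi\in(g-1)Y^\perp$.

If this kernel is nonzero, then (Z) shows that $(g-1)Y^\perp$ lies in the span of a special set. By Lemma 5.3 and reducedness, $g=r_X$ for some special $X$. Conversely, if $g=r_X$ is $Y$-reduced, then $X\cap Y=\varnothing$, so $(g-1)Y^\perp=\mathrm{span}\,X$ by (A). In all cases the kernel is therefore $\mathrm{span}\,N(g)$. This proves the estimate for any finite set of elements $g$.

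It remains to consider $|g|\to\infty$. Then $N(g)=\varnothing$, and the upper bound is clear. Any limit $h$ of $(g-1)/|g|$ is nonzero. Both $h$ and its adjoint for $(\cdot,\cdot)$ have totally isotropic image.

Spans of special sets are positive definite. Hence $hY^\perp\ne0$, since otherwise the image of the adjoint would lie in $\mathrm{span}\,Y$. A nonzero vector of $hY^\perp$ is isotropic, so it lies in no special span. By (Z), $\Phi(h_*\Pi_Y)$ is positive definite. Compactness now gives the lower bound. ∎

## 6. Representations with an invariant cone

Choose integers $h_j$ with $d_j\le h_j\le d_j^2$. Let $V_j^0$ be the traceless part of $\mathrm{Sym}^2W_j$, and put
$$V_j=V_j^0\oplus W_j^{\oplus h_j},\qquad V=V_1\oplus V_2 .$$
Identify the first $d_j$ copies of $W_j$ with $W_j\otimes W_j$, where $A_j$ acts on the first factor only. Define linear maps
$$\iota:\mathrm{Sym}^2W_j\to V_j,\quad\iota(m)=(m^0,m,0),$$
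$$o:V_j\to\mathrm{Sym}^2W_j,\quad o(y,B,*)=y-B-B^{t}.$$
Here $m^0$ is the traceless part of $m$, and $\xi^2$ is identified with $\xi\otimes\xi$.

For $1\ne g\in A_j$ we have
$$o\big((g-1)\iota m\big)=(g-1)_*m,\qquad\Phi\,o\big((g-1)V_j\big)\subset\mathcal E_{N(g)} .\tag{6.1}$$
The first identity is checked on $m=\xi^2$. The second follows from (C), because $o((r_X-1)V_j)\subset(\mathrm{span}\,X)\cdot W_j$. Also
$$r_u\,\iota m=\iota m\qquad\text{for }m\in\mathcal E_Y\text{ and }u\in Y .\tag{6.2}$$

Let $\mathcal J$ be the vector space of pairs $J=(J_1,J_2)$ of linear maps $J_1:V_1\to V_2$ and $J_2:V_2\to V_1$ such that
$$(r_v-1)J_1(r_u-1)=0,\qquad(r_u-1)J_2(r_v-1)=0$$
for all adjacent $u\in U_1$ and $v\in U_2$. For $J\in\mathcal J$, let $a\in A_1$ and $b\in A_2$ act on $V$ by
$$a(y_1,y_2)=\big(ay_1,\ y_2+J_1(a-1)y_1\big),\qquad b(y_1,y_2)=\big(y_1+J_2(b-1)y_2,\ by_2\big).$$
These formulas define actions of $A_1$ and $A_2$. If $u\sim v$, then the operators $r_u-1$ and $r_v-1$ on $V$ have product zero in both orders. We therefore get a representation
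$$\rho_J:\widetilde\Gamma\to\mathrm{SL}^\pm(V).$$

By (6.1) and (6.2), the pair $J^0=(\iota\Phi o,\iota\Phi o)$ lies in $\mathcal J$. For $\epsilon>0$ consider the open set
$$\mathcal O_\epsilon=\{K(J^0+J'):\ K>1/\epsilon,\ J'\in\mathcal J,\ |J'|<\epsilon\}\subset\mathcal J .$$

**Proposition 6.1.** *If $\epsilon$ is small enough, then for every $J\in\mathcal O_\epsilon$:*

1. *$\rho_J$ preserves a nonzero closed convex cone containing no line;*
2. *$\rho_J$ is faithful and is a quasi-isometric embedding;*
3. *for some $\gamma\in\widetilde\Gamma$, the spectral radius of $\rho_{tJ}(\gamma)$ tends to infinity as $t\to\infty$.*

*Proof.* Let $x_j(m)\in V$ be the vector with component $\iota m$ in $V_j$ and other component $0$. Put $\kappa=\max\{\kappa_0,2C_1/c_1\}$. Call $x_j(m)$ *elementary* if $m\in\mathcal K_Y(\kappa)$ for some special $Y\subset U_j$.

Let $\varphi\in V^*$ be the sum of the Euclidean traces of the two components in $W_j\otimes W_j$. There is $c_2>0$ such that $\varphi(x_j(m))\ge2c_2|x_j(m)|$ for all $m\ge0$. The set
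$$\mathcal C=\{x\in V:\varphi(x)\ge c_2|x|\}$$
is a closed convex cone containing no line. We shall prove that
$$\gamma x\in\mathcal C\quad\text{for every }\gamma\in\widetilde\Gamma\text{ and every elementary }x.\tag{6.3}$$

The plan is to apply a word one letter at a time. After each letter we keep one vector of a fixed shape and split off the rest as a sum of elementary vectors. These are handled by induction, each with its own normal form.

**Normal forms.** Let $x=x_j(m_0)$, where $t_0\Pi_{Y_0}\le m_0\le\kappa t_0\Pi_{Y_0}$ and $t_0>0$. By (6.2), the subgroup
$$G_0=\langle A_{3-j},\ r_u\ (u\in Y_0)\rangle<\widetilde\Gamma$$
fixes $x$. Write $\gamma=g_p\cdots g_1\gamma_0$, where $\gamma_0\in G_0$, $g_1\in A_j$, and the $g_k$ alternate between the two factors. Choose $p$ minimal. Subject to this, choose
$$\big(\mathrm{rank}(g_p-1),\dots,\mathrm{rank}(g_1-1)\big)$$
lexicographically minimal, with ranks taken on $W_1$ or $W_2$. By minimality of $p$, no $g_k$ is trivial. Put $Y_k=N(g_k)$.

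We claim that each $g_k$ is $Y_{k-1}$-reduced. Suppose that $g_k=r_Xr_Z$ with $X$ special, $X\cap Y_{k-1}=\varnothing$ and $\varnothing\ne Z\subset Y_{k-1}$. If $k=1$, absorb $r_Z$ into $\gamma_0$. If $k\ge2$, then $r_Z$ commutes with $g_{k-1}$, and we absorb it into $g_{k-2}$, or into $\gamma_0$ when $k=2$. This replaces $g_k$ by $r_X$ and leaves $g_{k+1},\dots,g_p$ unchanged. By (A), the rank of $g_k-1$ drops from $|X|+|Z|$ to $|X|$. This contradicts minimality and proves the claim.

**Applying one letter.** The operator norm of $g\in A_j$ on $V_j$ is $O(|g|^2)$. By (6.1), we can fix $\sigma>0$, independent of $J$, with two properties.

- If $e\in V_j$, $|e|\le\sigma t$ and $1\ne g\in A_j$, then
$$\pm\,\Phi\,o\big((g-1)e\big)\le\tfrac14c_1|g|^2t\,\Pi_{N(g)}.\tag{6.4}$$
- If $m\ge t\Pi_Y$ and $e\in V$ satisfies $|e|\le\sigma t$, then
$$x_j(m)+e\in\mathcal C,\qquad\varphi(x_j(m)+e)\gtrsim t.\tag{6.5}$$

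From now on we omit the subscripts that indicate the side. For $k\ge1$ put
$$t_k=\tfrac14c_1K|g_k|^2t_{k-1},\qquad m_k=t_k\Pi_{Y_k}.$$
Starting from $z_0=x$, we construct vectors $z_k=x(m_k)+e_k$ with $|e_k|\le\sigma t_k$ such that
$$g_kz_{k-1}=z_k+x(s_k),\tag{6.6}$$
where $x(s_k)$ is a sum of elementary vectors on the side opposite to $g_k$.

Write $g=g_k$ and $t=t_{k-1}$. The component of $z_{k-1}$ on the side of $g$ is $y=\iota m_{k-1}+e$, with $|e|\le\sigma t$. Put $\theta=\Phi\,o((g-1)e)$. By (6.1),
$$gz_{k-1}=x\Big(K\Phi\big((g-1)_*m_{k-1}\big)+K\theta\Big)+e_k,$$
where
$$e_k=z_{k-1}+(g-1)y+KJ'(g-1)y .$$
We have $|e_k|\lesssim(1+\epsilon K)|g|^2t\lesssim\epsilon t_k$. So $|e_k|\le\sigma t_k$ once $\epsilon$ is small, independently of $k$ and of the word.

Thus (6.6) holds with
$$s_k=K\Phi\big((g-1)_*(m_{k-1}-t\Pi_{Y_{k-1}})\big)+\Big[Kt\,\Phi\big((g-1)_*\Pi_{Y_{k-1}}\big)+K\theta-t_k\Pi_{Y_k}\Big].$$
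The first term is the image under $\Phi$ of a positive semidefinite form, so Lemma 5.2 decomposes it. By Lemma 5.4 and (6.4), the bracket lies between
$$\tfrac12c_1K|g|^2t\,\Pi_{Y_k}\qquad\text{and}\qquad C_1K|g|^2t\,\Pi_{Y_k}.$$
It therefore belongs to $\mathcal K_{Y_k}(\kappa)$. This completes the construction.

**Induction.** We prove (6.3) by induction on $p$, simultaneously for all $\gamma$ and all elementary $x$. The case $p=0$ is clear. In general, (6.6) gives
$$\gamma x=z_p+\sum_{k=1}^pg_p\cdots g_{k+1}\,x(s_k).$$
Each term of the sum lies in $\mathcal C$ by induction, and $z_p\in\mathcal C$ by (6.5). This proves (6.3). The closed convex cone generated by the orbits of the elementary vectors is invariant and lies in $\mathcal C$, which proves (1).

The same formula gives
$$\varphi(\gamma x)\gtrsim t_0\prod_{k=1}^p\big(\tfrac14c_1K|g_k|^2\big).\tag{6.7}$$
Now that (6.3) is known, this estimate holds for any alternating word in which each $g_k$ is $Y_{k-1}$-reduced.

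**Consequences.** Take $x=x_1(\Pi_\varnothing)$, so that $G_0=A_2$. Suppose $\rho_J(\gamma)=1$. If $\epsilon$ is small, then $K$ is large and (6.7) forces $p=0$. So $\gamma\in A_2$, and $A_2$ acts faithfully. Hence $\rho_J$ is faithful.

We may assume $c_1K/4\ge2$. Then for any $\gamma$, the estimate (6.7) gives
$$\sum_{k=1}^p(1+\log|g_k|)=O(1+\log|\rho_J(\gamma)|).$$
For fixed $J$ we have $|\rho_J(g_k^{-1})|=O(|g_k|^2)$. So $\log|\gamma_0|$ satisfies a bound of the same form. By [LMR], word length in the higher-rank lattice $A_j$ is $O(1+\log|g|)$. Hence the word length of $\gamma$ is $O(1+\log|\rho_J(\gamma)|)$. The opposite inequality holds for every representation, so (2) follows.

Finally, take $g_1\in A_1$ and $g_2\in A_2$ of infinite order. They are $\varnothing$-reduced and have $N(g_j)=\varnothing$. Applying (6.7) to the powers of $g_2g_1$ shows that the spectral radius of $\rho_J(g_2g_1)$ is at least $(c_1K/4)^2$. Replacing $J$ by $tJ$ replaces $K$ by $tK$, which proves (3). ∎

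## 7. Zariski density and proof of the theorem

**Proposition 7.1.** *If $d$ is large, then for all $J$ in a nonempty Zariski-open subset of $\mathcal J$, the Zariski closure of $\rho_J(\widetilde\Gamma)$ contains $\mathrm{SL}(V)$.*

*Proof.* The Lie algebra of the Zariski closure contains the Lie algebra $\mathfrak g(J)$ generated by the matrices
$$\hat a=\begin{pmatrix}a&0\\J_1a&0\end{pmatrix},\qquad\hat b=\begin{pmatrix}0&J_2b\\0&b\end{pmatrix},\qquad a\in\mathfrak{so}(W_1),\ b\in\mathfrak{so}(W_2).$$
The condition $\mathfrak g(J)=\mathfrak{sl}(V)$ is Zariski open. So it suffices to find one $J$ that satisfies it.

Given $J$, let $\mathfrak g_0$ be a limit of $\mathfrak g(tJ)$ in a Grassmannian, along some sequence of nonzero $t\to0$. It is a Lie algebra, and it contains the block diagonal copy of $\mathfrak a=\mathfrak{so}(W_1)\oplus\mathfrak{so}(W_2)$. It also contains
$$\lim_{t\to0}\frac{[\hat b,\hat a]}t=\begin{pmatrix}0&-aJ_2b\\bJ_1a&0\end{pmatrix}=[a,[b,w]],\qquad\text{where }w=\begin{pmatrix}0&J_2\\-J_1&0\end{pmatrix}.$$
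Neither $V_j$ has a trivial summand. So the product of the two Casimir operators is invertible on the off-diagonal matrices, and it sends $w$ into $\mathfrak g_0$. Hence $\mathfrak g_0$ contains the $\mathfrak a$-module generated by $w$.

By self-duality, the off-diagonal matrices form the $\mathfrak a$-module $(V_1\otimes V_2)^{\oplus2}$. It is a sum of absolutely irreducible modules $X\otimes Y$, where $X\in\{V_1^0,W_1\}$ and $Y\in\{V_2^0,W_2\}$. The equations defining $\mathcal J$ constrain each component of $w$ separately. A component of type $X\otimes Y$ can be any vector in
$$\mathcal J(X,Y)=\bigcap_{u\sim v}\ker\big((r_u-1)\otimes(r_v-1)\big).$$

For a reflection, $r_u-1$ has rank $1$ on $W_j$ and rank $d_j-1$ on $V_j^0$. There are $O(d^{3/2})$ edges. Hence
$$\dim\mathcal J(V_1^0,V_2^0)\ge\tfrac14d^4-O(d^{7/2}),$$
while $\mathcal J(V_1^0,W_2)$ and $\mathcal J(W_1,V_2^0)$ have dimension at least $\tfrac12d^3-O(d^{5/2})$.

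These three types have multiplicities $2$, $2h_2$ and $2h_1$, all of which are $O(d^2)$. So we can choose $J$ such that the components of $w$ of each of these types are linearly independent. The module generated by $w$ then contains all three isotypic components.

Consequently $\mathfrak g_0$ contains
$$\mathrm{Hom}(V_1^0,V_2),\quad\mathrm{Hom}(V_2,V_1^0),\quad\mathrm{Hom}(V_2^0,V_1),\quad\mathrm{Hom}(V_1,V_2^0).$$
These blocks connect all the summands of $V$ in both directions, so they generate $\mathfrak{sl}(V)$. Thus $\mathfrak g_0=\mathfrak{sl}(V)$, and so $\mathfrak g(tJ)=\mathfrak{sl}(V)$ for some $t$. ∎

*Proof of the Theorem.* Given a large $n$, choose $d_1=d\equiv2\pmod4$ with $d=\sqrt n/10+O(1)$. The number $\dim V_2^0=d_2(d_2+1)/2-1$ is odd for $d_2=d+2$ and even for $d_2=d+4$. Choose $d_2$ so that
$$n'=n-\dim V_1^0-\dim V_2^0$$
is even. In both cases $\gcd(d_1,d_2)=2$, and $n'\sim99d^2$. So we can write $n'=h_1d_1+h_2d_2$ with $d_1\le h_1<d_1+d_2$ and $d_2\le h_2\le d_2^2$. With these choices $\dim V=n$.

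Choose $A_j$-invariant lattices in the rational forms of the $V_j$. The space $\mathcal J$ is defined over $\mathbb Q$. The set $\mathcal O_\epsilon$ contains arbitrarily large balls of $\mathcal J$, so its integral points are Zariski dense in $\mathcal J$. We can therefore choose an integral $J\in\mathcal O_\epsilon$ that satisfies Proposition 7.1. Then $\rho_J(\widetilde\Gamma)\subset\mathrm{GL}_n(\mathbb Z)$. Put
$$\Gamma=\rho_J(\widetilde\Gamma)\cap\mathrm{SL}_n(\mathbb Z).$$

By Proposition 6.1, $\Gamma$ is isomorphic to a subgroup of index at most two in $\widetilde\Gamma$, and it is quasi-isometrically embedded. The group $\widetilde\Gamma$ is finitely presented, and it has (T) by Proposition 4.1(B). This proves (1) and (4).

The group $\Gamma$ is Zariski dense by the choice of $J$. In particular it is irreducible, so the cone of Proposition 6.1 has nonempty interior. This proves (3).

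If $\Gamma$ had finite index in $\mathrm{SL}_n(\mathbb Z)$, it would contain a nontrivial elementary matrix. Applying large positive and negative powers of this matrix to a generic point of the cone would show that the closed cone contains a line. So the index is infinite, which proves (2).

Finally, the representations $\rho_{tJ}$ with $t\ge1$ are faithful quasi-isometric embeddings that depend polynomially on $t$. Their determinant does not depend on $t$. By Proposition 6.1(3), the trace of some element of $\Gamma$ is a nonconstant polynomial in $t$. This proves (5). ∎

## References

[BL] H. Bass and A. Lubotzky, *Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture*, Ann. of Math. 151 (2000).

[BHV] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[B+] C. Bennett, D. DiVincenzo, T. Mor, P. Shor, J. Smolin and B. Terhal, *Unextendible product bases and bound entanglement*, Phys. Rev. Lett. 82 (1999).

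[DGK] J. Danciger, F. Guéritaud and F. Kassel, *Combination theorems in convex projective geometry*, arXiv:2407.09439.

[DJ] J. Dymara and T. Januszkiewicz, *Cohomology of buildings and their automorphism groups*, Invent. Math. 150 (2002).

[Ei] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.

[EJ] M. Ershov and A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).

[EJK] M. Ershov, A. Jaikin-Zapirain and M. Kassabov, *Property (T) for groups graded by root systems*, Mem. Amer. Math. Soc. 249 (2017); arXiv:1102.0031.

[Le] D. H. Lee, *Zariski dense hyperbolic 3-manifold groups in* $\mathrm{SL}(4,\mathbb Z)$, arXiv:2611.09051.

[Lu] A. Lubotzky, *Some more non-arithmetic rigid groups*, arXiv:1105.4785.

[LMR] A. Lubotzky, S. Mozes and M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).

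[Ma] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[MM] M. Mj and A. Mondal, *Property (T) for fiber products*, arXiv:2009.00279.

[Ts] K. Tsouvalas, *Fiber products of rank 1 superrigid lattices and quasi-isometric embeddings*, arXiv:2111.11586.

[Vi] E. B. Vinberg, *Discrete linear groups generated by reflections*, Math. USSR Izv. 5 (1971).
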